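\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\sT}{\mathsf T}
\newcommand{\sK}{\mathsf K}
\newcommand{\e}{\mathrm e}
\newcommand{\by}{{\boldsymbol y}}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\sr}{{\rm sr}}
\newcommand{\cb}{{\rm cb}}
\newcommand{\ac}{{\rm ac}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

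\title[An area law and a/c coupling for the Schr\"odinger energy]{An Area Law and Atomistic-to-Continuum Coupling for the Many-Electron Schr\"odinger Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state energy of the many-electron Coulomb Hamiltonian of a neutral system with point nuclei in three dimensions, which is the energy of exact density functional theory. We assume only that the nuclei have bounded charges and a minimal distance. We prove that cutting the system along the boundary of any bounded set changes the energy by at most a constant times the area of the cut, uniformly in the number and arrangement of the nuclei. No spectral gap is required. We deduce the Cauchy--Born rule with a rate, and consistency estimates for an atomistic-to-continuum coupling that do not depend on the size or contents of the atomistic region.
\end{abstract}

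\maketitle

\section{Introduction}

Atomistic-to-continuum (a/c) methods reserve an accurate model for the neighbourhood of a defect and describe the rest of a solid by Cauchy--Born elasticity. They presuppose that the energy of a piece of matter is determined by the nuclei in and near that piece. In quantum mechanics this premise, a form of Kohn's nearsightedness \cite{Kohn}, needs proof, since the Coulomb interaction is not integrable and electrons can move over any distance. Couplings for density functional theory were proposed in \cite{GBO,GLE}. As a first step towards their analysis, Langwallner, Ortner and S\"uli \cite{LOS} treated a linear one-dimensional model in which the two regions communicate through boundary conditions for a field. In three dimensions the Cauchy--Born rule is known for the Thomas--Fermi--von Weizs\"acker model \cite{BLL}, whose energy density is exponentially local \cite{NO}, and for Kohn--Sham insulators under stability conditions \cite{EL}. Couplings have been analyzed for tight binding models \cite{CO}. All of these are effective one-body theories; see \cite{GLO} for a survey.

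For the many-electron Schr\"odinger operator, the thermodynamic limit is known to exist for mobile, periodic and random nuclei \cite{LiLe,Fef,HLS,BL}. The main localization tool is the Graf--Schenker inequality \cite{GS}. It bounds the energy from below by an average over tilings, with an error proportional to the total number of particles. Rates are available once the direct Coulomb energy has been subtracted \cite{LLS}, and additivity up to surface terms is known for the classical one-component plasma \cite{AS}. We know of no corresponding result for electrons and nuclei.

In this article we work with the full Schr\"odinger energy $\E(\by)$ of a nuclear configuration $\by$. Our main result, Theorem \ref{th:area}, is the \emph{area law}
\begin{equation}\label{eq:intro}
 \bigl|\E(\by)-\E(\by\cap A)-\E(\by\setminus A)\bigr|\le C\,P(A),
\end{equation}
where $A$ is any bounded set and $P(A)$ is the number of unit balls needed to cover $\partial A$. The constant depends only on the largest nuclear charge and the minimal distance between nuclei. The energy that a ground state stores in $A$ also equals $\E(\by\cap A)$ up to $CP(A)$. These are the estimates one would have for an interaction of finite range. They hold equally for metals, ionic crystals, amorphous bodies, and bodies with cracks or voids, and their order is optimal. From them we derive the Cauchy--Born rule for the energy and the forces, and error bounds for an a/c coupling.

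The proof shows that a conducting layer along $\partial A$ lowers the energy by at most $CP(A)$. The charges induced in the layer are traded, one at a time, for electrons added to or removed from the system. The electron to be removed may be arbitrarily far away. We select it by a stopped random walk, and the central observation is that this selection costs a bounded amount of kinetic energy, however far the walk travels.

Several ingredients have precedents. The smearing of charges is Onsager's \cite{Ons}. Lemma \ref{lem:local} uses the weighted one-electron argument of Benguria and Lieb (see \cite{Lieb}). Our walks play the role that harmonic measure has in the maximum principle for classical Coulomb gases \cite{Thoma}, and one of them uses Nummelin's splitting \cite{Num}. Replacing the conductor by classical charges is in the spirit of the approximating Hamiltonian method \cite{Bog}. Neumann problems for the field appear in \cite{LOS,AS}, the restriction of many-body states in \cite{Lew}, and the field estimate in Lemma \ref{lem:deform} is a commutator estimate of the type proved in \cite{RS}. Local screening bounds for molecules, and the kinetic cost of noisy observations, are also central to the recent preprint \cite{OAI} on the ionization conjecture. The proofs below rely on none of these works.

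Section \ref{sec:screen} treats the insertion and removal of charges. In Section \ref{sec:bc} we decouple the field and prove the area law. The Cauchy--Born energy is constructed in Section \ref{sec:cb}, and the a/c method is analyzed in Section \ref{sec:ac}.

\subsection{Field-based formulation of the Coulomb energy}
Fix $Z_{\max}\in\mathbb N$ and $\varsigma\in(0,1]$. A \emph{configuration} $\by$ is a finite, possibly empty, set of nuclei with positions $y_k\in\R^3$ and charges $Z_k\in\{1,\dots,Z_{\max}\}$, such that $|y_k-y_{k'}|\ge\varsigma$ for $k\ne k'$. Let $Z_\by=\sum_kZ_k$. With $N$ electrons at $\bx=(x_1,\dots,x_N)$ the charge distribution is
\[
 q=\sum_kZ_k\delta_{y_k}-\sum_{j=1}^N\delta_{x_j}=:\sum_\alpha q_\alpha\delta_{\xi_\alpha}.
\]
In suitable units, with $G(x)=1/(4\pi|x|)$, the Hamiltonian on $\bigwedge^NL^2(\R^3;\mathbb C^2)$ and the Born--Oppenheimer energy are
\[
 H_N(\by)=-\sum_{j=1}^N\Delta_j+\sum_{\alpha<\beta}q_\alpha q_\beta G(\xi_\alpha-\xi_\beta),
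 \qquad \E(\by)=\inf\operatorname{spec}H_{Z_\by}(\by).
\]

Fix a smooth radial probability density $\chi$ supported in the unit ball. By Newton's theorem the kernels
\[
 U=G-\chi*G,\qquad v=G-\chi*\chi*G
\]
lie between $0$ and $G$, and vanish for $|x|\ge1$ and $|x|\ge2$, respectively. Set $\D(f)=\int f\,(G*f)$, $\mu=\chi*q$ and $\phi=G*\mu$. Then
\begin{equation}\label{eq:split}
 H_N=H_N^\sr+\tfrac12\D(\mu),\qquad
 H_N^\sr=-\sum_j\Delta_j+\sum_{\alpha<\beta}q_\alpha q_\beta v(\xi_\alpha-\xi_\beta)-\tfrac12\D(\chi)\sum_\alpha q_\alpha^2 .
\end{equation}
The interactions in $H_N^\sr$ have finite range. The rest is carried by the field $\phi$. Let $\HH=\{\varphi\in H^1_{\rm loc}(\R^3):\nabla\varphi\in L^2\}=\dot H^1(\R^3)+\R$. If $\int\mu=0$, then $\int\nabla\phi\cdot\nabla\varphi=\int\mu\varphi$ for all $\varphi\in\HH$, and
\begin{equation}\label{eq:var}
 \D(\mu)=\int|\nabla\phi|^2=\max_{\varphi\in\HH}\Bigl\{2\int\mu\varphi-\int|\nabla\varphi|^2\Bigr\}.
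\end{equation}

\subsection{Notation}
Positive constants $c,C$, including those implicit in $\OO(\cdot)$, depend only on $Z_{\max}$ and $\varsigma$ unless stated otherwise. The letter $Q$ denotes a \emph{unit cube} $n+[0,1)^3$ with $n\in\Z^3$. We write $B_r(a)$ for balls, $\chi_a=\chi(\cdot-a)$ for translates, and $N_A$ for the number of electrons in $A$. Unmarked norms of functions are $L^2$-norms. For a nonempty bounded set $A$, $P(A)\ge1$ is the least number of closed unit balls that cover $\partial A$.

A \emph{state} is a normalized antisymmetric function $\Psi\in H^1$, and $\la\cdot\ra$ is the expectation in $\Psi$. Inequalities between Hamiltonians are meant in the form sense, and it suffices to test them on smooth states of compact support. We often use that a potential whose $L^2(Q)$-norms are at most $M$ is bounded above by $-\frac12\Delta+C(M)$. An \emph{approximate ground state} of an $N$-electron Hamiltonian $H$ is a state in its domain with $\|(H-\inf\operatorname{spec}H)\Psi\|\le1/(N+1)$. Such states exist by the spectral theorem.

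\section{Screening of Auxiliary Charges}\label{sec:screen}

In this section we fix $\by$ and a measurable potential $0\le V\le1$. No constant depends on either. An \emph{auxiliary charge} is a finitely supported integer-valued measure $\tau$ on $\R^3$. It acts on the system through the density $\chi*\tau$:
\[
 H_N(\tau)=H_N(\by)-\sum_jV(x_j)+\int\phi\dd\tau+\tfrac12\D(\chi*\tau),\qquad E_N(\tau)=\inf\operatorname{spec}H_N(\tau).
\]
The system is neutral when $N$ equals $N(\tau)=Z_\by+\tau(\R^3)$. If $N(\tau)\ge0$ we write $E(\tau)=E_{N(\tau)}(\tau)$. We measure $\tau$ by
\[
 m(\tau)=1+\max_Q|\tau|(Q),\qquad \|\tau\|_*^2=\sum_Q|\tau|(Q)^2 .
\]
Let $\Phi_\tau=G*(q+\chi*\tau)$ be the total potential and $\bar\Phi_\tau=\chi*\Phi_\tau$. Then
\begin{equation}\label{eq:addtau}
 H_N(\tau\pm\delta_a)=H_N(\tau)\pm\bar\Phi_\tau(a)+\tfrac12\D(\chi).
\end{equation}
Our aim is Proposition \ref{prop:aux}, which bounds the energy that can be gained from $\tau$.

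\subsection{Localization by stopped random walks}
Let $p=p(\bx,\omega)\ge0$, where $\omega$ ranges over a $\sigma$-finite measure space and $\sqrt p\in H^1_{\rm loc}(\R^{3N};L^2(\mathrm d\omega))$. We set
\[
 \J(p)=\int|\nabla_\bx\sqrt p|^2\dd\omega .
\]
This function of $\bx$ is a quarter of the Fisher information. By the Cauchy--Schwarz inequality it does not increase when part of the variable $\omega$ is summed or integrated out. If $\int p\dd\omega=1$ and $\Psi$ is a smooth state of compact support, then the functions $\Psi_\omega=\sqrt{p(\cdot,\omega)}\,\Psi$ satisfy the IMS formula
\begin{equation}\label{eq:ims}
 \int\|\nabla\Psi_\omega\|^2\dd\omega=\|\nabla\Psi\|^2+\la\J(p)\ra .
\end{equation}

We obtain $p$ from a walk in $\R^3$. From $z$ it either moves to $z'$ with density $\sT(z,z')\ge0$, or stops with outcome $\omega$ with density $\sK(z,\omega)\ge0$. Thus $\int\sT\dd z'+\int\sK\dd\omega=1$. We assume that $\sqrt{\sT(z,\cdot)}$ and $\sqrt{\sK(z,\cdot)}$ are $L^2$-valued Lipschitz functions of $\bx$, uniformly in $z$. For an initial probability density $\nu$ independent of $\bx$, define
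\[
 g_0=\nu,\quad g_{n+1}=\int g_n(z)\sT(z,\cdot)\dd z,\quad g=\sum_{n\ge0}g_n,\quad p=\int g(z)\sK(z,\cdot)\dd z,\quad s=1-\int p\dd\omega .
\]
Here $s$ is the probability that the walk never stops.

\begin{lemma}\label{lem:walk}
Let $\iota(z)=\J(\sT(z,\cdot))+\J(\sK(z,\cdot))$. If $\int g\iota$ is a bounded function of $\bx$, then $\sqrt p$ and $\sqrt s$ belong to $H^1_{\rm loc}$, and
\[
 \J(p)+|\nabla_\bx\sqrt s|^2\le\int g\iota\dd z .
\]
\end{lemma}

\begin{proof}
Regard $g_n(z)\sT(z,z')$ and $g_n(z)\sK(z,\omega)$ as one density on the disjoint union of two product spaces. Its value of $\J$ is $\J(g_n)+\int g_n\iota$; the mixed term vanishes because the kernels have total mass one. Let $p^{(n)}=\int g_n(z)\sK(z,\cdot)\dd z$. Integrating out $z$ gives
\[
 \J(g_{n+1})+\J(p^{(n)})\le\J(g_n)+\int g_n\iota .
\]
We sum over $n<L$ and use $\J(g_0)=0$ to obtain
\[
 \J\Bigl(\sum_{n<L}p^{(n)}\Bigr)+\Bigl|\nabla_\bx\Bigl(\int g_L\Bigr)^{1/2}\Bigr|^2\le\int g\iota .
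\]
As $L\to\infty$ the sum increases to $p$ and $\int g_L$ decreases to $s$. The square roots converge in $L^2_{\rm loc}$, and weak lower semicontinuity gives the result.
\end{proof}

Our walks use the probability density $w(z)=\e^{-|z|}/(8\pi)$, whose Fourier transform is $(1+|k|^2)^{-2}$. It follows that
\[
 \Gamma:=G-w*G=\e^{-|\cdot|}G+w,\qquad w\le\Gamma\le G1_{B_1(0)}+3w .
\]
In each case we will have $\sT(z,z')\le w(z'-z)$ and $\nu=\chi*\nu_0$ for a probability measure $\nu_0$. Let $\tilde g$ be a partial sum of $g$, or $g$ itself if it is integrable, and put $h=w*\tilde g$. Since $\chi\le Cw*\chi$, we have $\tilde g\le\nu+h\le Ch$. Therefore
\begin{equation}\label{eq:harnack}
 h(z)\le\e^{|z-z'|}h(z'),\qquad h\le\Gamma*\tilde g\le Ch .
\end{equation}

\subsection{Inserting an electron}
To add an electron near a point $a$, we walk from $a$ until we find a small ball free of electrons. Each electron passed on the way makes the mean potential more attractive, and this gain pays for the search.

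\begin{lemma}\label{lem:insert}
For all $N\ge0$, $\tau$ and $a\in\R^3$,
\[
 H_N(\tau)-\bar\Phi_\tau(a)\ge E_{N+1}(\tau)+c\sum_{j=1}^N\e^{-|x_j-a|}-Cm(\tau).
\]
\end{lemma}

\begin{proof}
Let $m=m(\tau)$ and $0<r\le\frac12$. Define $\vartheta(z)=\frac\pi2\min\{1,(\min_j|z-x_j|/r-1)_+\}$, with $\vartheta=\frac\pi2$ if $N=0$, and
\[
 \nu=\chi_a,\qquad \sT(z,z')=w(z'-z)\cos^2\vartheta(z'),\qquad \sK(z,\omega)=w(\omega-z)\sin^2\vartheta(\omega),\quad\omega\in\R^3 .
\]
We have $|\nabla_\bx\vartheta|\le\pi/(2r)$. Both $\cos\vartheta$ and $\nabla_\bx\vartheta$ vanish almost everywhere outside $O=\bigcup_jB_{2r}(x_j)$. Since $|O|\le CN$, the mass of $\sT(z,\cdot)$ is bounded away from $1$, uniformly in $z$ and $\bx$. Hence $\int g$ is bounded and $s=0$. With $h=w*g$,
\[
 g=\chi_a+h\cos^2\vartheta,\qquad p=h\sin^2\vartheta .
\]
Let $\Sigma=\sum_jh(x_j)$. By \eqref{eq:harnack}, $\int_Oh\le Cr^3\Sigma$. This and Lemma \ref{lem:walk} give
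\begin{equation}\label{eq:ins1}
 \int h=\int g\le1+Cr^3\Sigma,\qquad \J(p)\le Cr^{-2}\int_Oh\le Cr\Sigma .
\end{equation}

Choose a real radial $f\in C_c^\infty(B_r(0))$ with $\|f\|=1$ and $\|\nabla f\|\le C/r$, and a fixed spin. The function $\Psi_\omega=\sqrt{p(\cdot,\omega)}\,\Psi$ vanishes whenever an electron lies in $B_r(\omega)$. Its antisymmetrized product with $f(\cdot-\omega)$ therefore has no exchange terms. We use this product as a trial function for $E_{N+1}(\tau)$ and integrate over $\omega$.

For given $\bx$, the new electron has mean density $f^2*p$. Since $p-\chi_a=w*g-g$,
\[
 G*f^2*p=G*\chi_a-\psi,\qquad \psi=\Gamma*g+(G-G*f^2)*p .
\]
Newton's theorem, $p\le h$ and \eqref{eq:harnack} imply $h\le\psi\le Ch$. The positive charge in each unit cube is at most $Cm$. The mean Coulomb energy of the new electron is thus
\[
 -\bar\Phi_\tau(a)+\int\psi\dd(q+\chi*\tau)\le-\bar\Phi_\tau(a)-\Sigma+Cm\int h .
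\]
Together with \eqref{eq:ims}, \eqref{eq:ins1} and $V\ge0$ this yields
\[
 E_{N+1}(\tau)\le\bigl\la H_N(\tau)-\bar\Phi_\tau(a)-(1-Cr-Cmr^3)\Sigma\bigr\ra+C(r^{-2}+m).
\]
We take $r=cm^{-1/3}$ with $c$ small, and use $h\ge w*\chi_a\ge c\,\e^{-|\cdot-a|}$.
\end{proof}

\begin{lemma}\label{lem:one}
Let $1\le i\le N$ and $n_i=\sum_{j=1}^N\e^{-|x_i-x_j|}$. On $H^1$-functions that are antisymmetric in the electrons other than the $i$-th,
\begin{align}
 H_N(\tau)+\bar\Phi_\tau(x_i)&\ge E_{N-1}(\tau)-Cm(\tau),\label{eq:drop}\\
 H_N(\tau)-E_N(\tau)&\ge-\tfrac12\Delta_i+\sum_{j\ne i}U(x_i-x_j)+c\,n_i-Cm(\tau).\label{eq:move}
\end{align}
\end{lemma}

\begin{proof}
A superscript $(i)$ indicates that the $i$-th electron is omitted, so that
\[
 H_N(\tau)=H_{N-1}^{(i)}(\tau)-\Delta_i-V(x_i)-\Phi_\tau^{(i)}(x_i).
\]
We have $\Phi_\tau^{(i)}=\bar\Phi_\tau^{(i)}+U*(q^{(i)}+\chi*\tau)$. The nuclei and $\tau$ contribute at most $-\frac12\Delta_i+Cm(\tau)$ to the last term. Hence
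\[
 H_N(\tau)\ge H^{(i)}_{N-1}(\tau)-\bar\Phi^{(i)}_\tau(x_i)-\tfrac12\Delta_i+\sum_{j\ne i}U(x_i-x_j)-Cm(\tau).
\]
Now \eqref{eq:drop} follows from $\bar\Phi_\tau^{(i)}(x_i)=\bar\Phi_\tau(x_i)+(\chi*G)(0)$. For \eqref{eq:move} we freeze the $i$-th electron and apply Lemma \ref{lem:insert} to the others, with $a=x_i$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Psi$ be an approximate ground state of $H_N(0)$. For every unit cube $Q$,
\[
 \la N_Q^2\ra+\sum_j\|1_Q(x_j)\nabla_j\Psi\|^2+\Bigl\la\sum_{\alpha\ne\beta}\frac{1_Q(\xi_\alpha)1_{\{|\xi_\alpha-\xi_\beta|\le4\}}}{|\xi_\alpha-\xi_\beta|}\Bigr\ra\le C .
\]
\end{lemma}

\begin{proof}
Fix $a\in Q$. Let $\eta_i=\e^{-|x_i-a|/2}$ and $n=\sum_i\eta_i^2\le N$, and abbreviate $H=H_N(0)$, $E=E_N(0)$. Expanding the gradients gives
\[
 \sum_i\la\eta_i\Psi,(H-E)\eta_i\Psi\ra=\operatorname{Re}\la n\Psi,(H-E)\Psi\ra+\tfrac14\la n\ra\le1+\tfrac14\la n\ra .
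\]
We bound each term on the left by \eqref{eq:move}. By the Cauchy--Schwarz inequality, $\sum_i\eta_i^2n_i\ge c\sum_{Q'}\e^{-\operatorname{dist}(a,Q')}N_{Q'}^2\ge cn^2$. Thus
\[
 \tfrac12\sum_i\|\nabla_i(\eta_i\Psi)\|^2+\Bigl\la\sum_{i\ne j}\eta_i^2U(x_i-x_j)\Bigr\ra+c\la n^2\ra\le1+C\la n\ra .
\]
It follows that $\la n^2\ra\le C$, and then that the whole left-hand side is bounded. This controls $N_Q$, the kinetic energy and, since $G\le U+C$, the pairs of electrons. Pairs of an electron and a nucleus are controlled by the local kinetic energy and Hardy's inequality. Pairs of nuclei are controlled by $\varsigma$.
\end{proof}

\subsection{Removing an electron}
A positive auxiliary charge must be removed together with a negative charge that sits at a comparable or lower potential. The potential is superharmonic away from the negative charges, so a random walk finds one.

\begin{lemma}\label{lem:remove}
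Let $N(\tau)\ge0$ and $\tau(\{a\})>0$. There is an auxiliary charge $\tilde\tau$, equal either to $\tau-\delta_a$ or to $\tau-\delta_a+\delta_{a'}$ with $\tau(\{a'\})<0$, such that $N(\tilde\tau)\ge0$ and
\[
 E(\tilde\tau)\le E(\tau)+Cm(\tau).
\]
\end{lemma}

\begin{proof}
Let $N=N(\tau)$, $m=m(\tau)$ and $\tau'=\tau-\delta_a$. Choose a smooth state $\Psi$ of compact support with $\la H_N(\tau)\ra\le E(\tau)+1$. We list the negative unit charges of $\tau$, with multiplicity, as $x_{N+1},\dots,x_{N'}$. These points are fixed and are not part of $\bx$. By neutrality $N'\ge1$. For $i\le N$ let $n_i$ be as in Lemma \ref{lem:one}, and for $i>N$ let $n_i=m$. Then $|\nabla_\bx n_i|\le2n_i$, and $\sum_{x_i\in B}1/n_i\le C$ for every closed unit ball $B$.

\emph{1. The walk.} The outcomes are $i\in\{1,\dots,N'\}$, and
\[
 \sK(z,i)=\frac{c_0}{n_i}\,w(z-x_i),\qquad \sT(z,z')=w(z'-z)-\sum_i\sK(z,i)\chi(z'-x_i).
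\]
The kernel $\mathsf B(z,z')=\sum_i\sK(z,i)1_{\{|z'-x_i|\le1\}}$ is at most $Cc_0w(z'-z)$. We can therefore fix an absolute constant $c_0>0$ such that $\sT(z,z')\ge\frac12w(z'-z)$. Moreover, $|\nabla_\bx\sK|\le3\sK$ and $|\nabla_\bx\sT|\le C\mathsf B$. Hence
\[
 \iota(z)\le C\sum_i\sK(z,i)+C\int\frac{\mathsf B(z,z')^2}{w(z'-z)}\dd z'\le C\sum_i\sK(z,i).
\]
In words, the cost of a step is bounded by the probability of stopping at that step. Lemma \ref{lem:walk} gives
\begin{equation}\label{eq:rem1}
 \J(p)+|\nabla_\bx\sqrt s|^2\le C\sum_ip_i .
\end{equation}

\emph{2. The potential at the end of the walk.} Let $\tilde g=\sum_{n<L}g_n$, $h=w*\tilde g$ and $p_i^L=c_0h(x_i)/n_i$, so that $p_i^L\uparrow p_i$. Summing the recursion for $g_n$ gives
\[
 g_L+\sum_ip_i^L\chi_{x_i}=\nu+w*\tilde g-\tilde g .
\]
We integrate this against $\Phi_{\tau'}$. By \eqref{eq:harnack} the last two terms contribute
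\[
 -\int\Gamma*\tilde g\dd(q+\chi*\tau')\le C\sum_ih(x_i)\le C\sum_ip_in_i .
\]
Also $\int g_L\Phi_{\tau'}\to0$ as $L\to\infty$. Indeed, $\int g_L\le1$ and $\|g_L\|_\infty\le\|w^{*L}\|_\infty\to0$, while $\Phi_{\tau'}$ is locally integrable and vanishes at infinity. Thus
\begin{equation}\label{eq:rem2}
 \sum_ip_i\bigl(\bar\Phi_{\tau'}(x_i)-Cn_i\bigr)\le\int\nu\,\Phi_{\tau'} .
\end{equation}

\emph{3. Walks that escape.} From now on $p,s$ refer to $\nu=\chi_a$. Let $p^\infty$ refer to $\nu=\chi*\nu_0$, with $\nu_0$ uniform on a large sphere. We take the sphere so large that, for $\bx\in\operatorname{supp}\Psi$, all charges lie in the cavity of $\operatorname{supp}\nu$. The total charge of $q+\chi*\tau'$ is $-1$, so by Newton's theorem the right-hand side of \eqref{eq:rem2} is then negative.

The first step of the walk shows that $\sum_ip_i^\infty$ is locally bounded away from zero. Set
\[
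 \hat p=p^\infty\Big/\sum_ip_i^\infty,\qquad \pi=p+s\hat p .
\]
Differentiating the unit vector $\sqrt{\hat p}$ gives $\J(\hat p)\le\J(p^\infty)/\sum_ip_i^\infty$, which is bounded by \eqref{eq:rem1}. Furthermore $\J(\pi)\le\J(p)+|\nabla_\bx\sqrt s|^2+s\J(\hat p)$. We conclude that, on $\operatorname{supp}\Psi$,
\begin{equation}\label{eq:rem3}
 \sum_i\pi_i=1,\qquad \J(\pi)\le C,\qquad \sum_i\pi_i\bar\Phi_{\tau'}(x_i)\le\bar\Phi_{\tau'}(a)+C\sum_i\pi_in_i .
\end{equation}

\emph{4. The energy.} Let $\Psi_i=\sqrt{\pi_i}\,\Psi$. For $i\le N$ this function is antisymmetric in the electrons other than the $i$-th. For $i>N$ it is fully antisymmetric. By \eqref{eq:ims},
\begin{equation}\label{eq:rem4}
 \sum_i\bigl\la\Psi_i,(H_N(\tau)-E(\tau))\Psi_i\bigr\ra\le C .
\end{equation}
The terms with $i>N$ are nonnegative, and \eqref{eq:move} applies to the others. Hence $\la\sum_i\pi_in_i\ra\le Cm$. By \eqref{eq:addtau}, $H_N(\tau)\ge H_N(\tau')+\bar\Phi_{\tau'}(a)$. Inserting this into \eqref{eq:rem4} and using \eqref{eq:rem3}, we get
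\[
 \sum_i\bigl\la\Psi_i,(H_N(\tau')+\bar\Phi_{\tau'}(x_i))\Psi_i\bigr\ra\le E(\tau)+Cm .
\]
For $i\le N$ the operator on the left is at least $E(\tau')-Cm$, by \eqref{eq:drop}. For $i>N$ it is at least $E(\tau'+\delta_{x_i})-C$, by \eqref{eq:addtau}. Since $\sum_i\|\Psi_i\|^2=1$, one of these choices has the required property.
\end{proof}

\begin{proposition}\label{prop:aux}
There is a constant $\Lambda=\Lambda(Z_{\max},\varsigma)$ such that $E(0)\le E(\tau)+\Lambda\|\tau\|_*^2$ whenever $N(\tau)\ge0$.
\end{proposition}

\begin{proof}
Let $\tau\ne0$. Choose an atom $a$ of $\tau$ in a cube where $|\tau|(Q)$ attains its maximum $m_0\ge1$. If $\tau(\{a\})>0$, take $\tilde\tau$ from Lemma \ref{lem:remove}. Otherwise let $\tilde\tau=\tau+\delta_a$, and use \eqref{eq:addtau} and Lemma \ref{lem:insert} for $\tilde\tau$. In both cases $E(\tilde\tau)\le E(\tau)+Cm_0$ and $\|\tilde\tau\|_*^2\le\|\tau\|_*^2-m_0$. The claim follows by induction on $|\tau|(\R^3)$.
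\end{proof}

\begin{corollary}\label{cor:nuc}
If $\by'\subset\by$, then $\E(\by)\le\E(\by')+C\,\#(\by\setminus\by')$.
\end{corollary}

\begin{proof}
We may assume that $\by'$ is obtained by deleting the $k$-th nucleus. Take $V=0$ and $\tau=-Z_k\delta_{y_k}$, so that $N=N(\tau)=Z_{\by'}$. Then
\[
 H_N(\tau)\le H_N(\by')+Z_k\bigl(U*(q-Z_k\delta_{y_k})\bigr)(y_k)+C\le H_N(\by')+C,
\]
and Proposition \ref{prop:aux} applies.
\end{proof}

\section{Boundary Conditions for the Field}\label{sec:bc}

\subsection{A conducting layer}
Let $S$ be a nonempty finite union of unit cubes and let $0<\kappa\le1$. We make $S$ a weak conductor by adding a mass term to \eqref{eq:var}. For compactly supported $f\in L^2$ define
\[
 \D_S(f)=\max_{\varphi\in\HH}\Bigl\{2\int f\varphi-\int|\nabla\varphi|^2-\kappa\int_S\varphi^2\Bigr\}.
\]
The maximizer $\varphi[f]$ is unique and linear in $f$. The induced charge $\sigma[f]=-\kappa1_S\varphi[f]$ satisfies
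\begin{equation}\label{eq:induced}
 -\Delta\varphi[f]=f+\sigma[f],\qquad\int(f+\sigma[f])=0,\qquad \D_S(f)=\D(f+\sigma[f])+\kappa^{-1}\|\sigma[f]\|^2 .
\end{equation}
We first estimate how the induced charge responds when one electron moves.

\begin{lemma}\label{lem:V}
The function $V_S(x)=\sum_{l=1}^3\|\sigma[\partial_l\chi_x]\|^2$ satisfies $V_S\le C\kappa$ and $\sum_Q\sup_QV_S\le C|S|$, with $C$ independent of $\kappa$ and $S$.
\end{lemma}

\begin{proof}
Integration by parts gives $\D_S(\partial_l\chi_x)\le\|\chi\|^2$, so the first bound follows from \eqref{eq:induced}. For the second we apply the embedding $H^2(Q)\subset L^\infty(Q)$ to the $L^2$-valued map $x\mapsto\sigma[\partial_l\chi_x]$. It then suffices to prove
\begin{equation}\label{eq:hs}
 \int_{\R^3}\|\sigma[\partial_l\zeta_x]\|^2\dd x\le C|S|
\end{equation}
when $\zeta$ is a derivative of $\chi$ of order at most two.

Fix $a\in S$. Let $f=\partial_l\zeta_x$ and $\tilde f=\chi_a-\kappa1_SU_a$. From $\delta_a=\chi_a-\Delta U_a$, \eqref{eq:induced} and the symmetry of $f\mapsto\varphi[f]$, we obtain
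\[
 \varphi[f](a)=\int\tilde f\varphi[f]+\int U_af=-\int\zeta_x\,\partial_l\varphi[\tilde f]+\int U_a\,\partial_l\zeta_x .
\]
The ball $B_2(a)$ contains a cube of $S$ and the support of $\tilde f$, and $\|\tilde f\|\le C$. Poincar\'e's inequality on this ball gives $\|\nabla\varphi[\tilde f]\|^2\le\D_S(\tilde f)\le C/\kappa$. By Young's inequality, $\int|\varphi[\partial_l\zeta_x](a)|^2\dd x\le C/\kappa$. Multiplying by $\kappa^2$ and integrating over $a\in S$ proves \eqref{eq:hs}.
\end{proof}

\begin{proposition}\label{prop:cond}
There exists $\kappa=\kappa(Z_{\max},\varsigma)\in(0,1]$ such that, for all $\by$, $S$ and $N\ge0$,
\[
 H_N^\sr(\by)+\tfrac12\D_S(\mu)\ge\E(\by)-C|S| .
\]
\end{proposition}

\begin{proof}
Take $\kappa$ so small that $V_S\le1$, and use Section \ref{sec:screen} with $V=V_S$. We replace $\sigma=\sigma[\mu]$, which depends on $\bx$, by a random auxiliary charge with mean $\sigma$.

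Let $\omega=(\Pi_+,\Pi_-)$ be a pair of independent Poisson processes on $S$ with intensities
\[
 \lambda_\pm=\tfrac12\bigl(\sqrt{1+\sigma^2}\pm\sigma\bigr).
\]
Let $p(\bx,\omega)$ be the density of their law with respect to the law for intensity one. It is symmetric in the electrons, and
\[
 \int\sqrt{p(\bx,\omega)p(\bx',\omega)}\dd\omega=\exp\Bigl(-\tfrac12\sum_\pm\bigl\|\sqrt{\lambda_\pm(\bx)}-\sqrt{\lambda_\pm(\bx')}\bigr\|_{L^2(S)}^2\Bigr).
\]
Hence $\sqrt p$ is Lipschitz in $\bx$, and
\begin{equation}\label{eq:poisson}
 \J(p)=\sum_\pm\int_S|\nabla_\bx\sqrt{\lambda_\pm}|^2=\int_S\frac{|\nabla_\bx\sigma|^2}{4\sqrt{1+\sigma^2}}\le\sum_jV_S(x_j).
\end{equation}

By \eqref{eq:induced}, $\int\sigma=N-Z_\by$. Fix $a_0\in S$ and define
\[
 n_\omega=(\Pi_+-\Pi_-)(S)-(N-Z_\by),\qquad \tau_\omega=\Pi_+-\Pi_--n_\omega\delta_{a_0}.
\]
Then $\tau_\omega$ depends on $\omega$ only, and $N(\tau_\omega)=N$. Let $\mathbb E$ denote the mean with respect to $p(\bx,\cdot)$, and let $\lambda=\lambda_++\lambda_-=\sqrt{1+\sigma^2}$. The formulas for the first two moments of a Poisson process give $\mathbb E\tau_\omega=\sigma$ and
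\begin{align*}
 \mathbb E\,\D(\chi*\tau_\omega)&=\D(\chi*\sigma)+\int_S\lambda(a)\D(\chi_a-\chi_{a_0})\dd a\le\D(\sigma)+C(|S|+\|\sigma\|^2),\\
 \mathbb E\,\|\tau_\omega\|_*^2&\le2\sum_{Q\subset S}\Bigl(\int_Q\lambda\Bigr)^2+4\int_S\lambda\le C(|S|+\|\sigma\|^2).
\end{align*}

Let $\Psi$ be a smooth state of compact support. We apply Proposition \ref{prop:aux} for each $\omega$. By \eqref{eq:poisson}, the potential $-V_S$ absorbs the localization error in \eqref{eq:ims}. Using \eqref{eq:split} we find
\begin{align*}
 E(0)&\le\int\bigl\la\Psi_\omega,(H_N(\tau_\omega)+\Lambda\|\tau_\omega\|_*^2)\Psi_\omega\bigr\ra\dd\omega\\
 &\le\bigl\la H_N^\sr+\tfrac12\D(\mu+\sigma)+C_1\|\sigma\|^2\bigr\ra+C_1|S| ,
\end{align*}
where $C_1$ does not depend on $\kappa$. We choose $\kappa\le1/(2C_1)$. By \eqref{eq:induced} the last expectation is then at most $\la H_N^\sr+\frac12\D_S(\mu)\ra$.

Finally we remove $V_S$ from $E(0)$. We use an approximate ground state of $H_{Z_\by}(0)$ as a trial state for $\E(\by)$. Lemmas \ref{lem:local} and \ref{lem:V} give $\E(\by)\le E(0)+1+C\sum_Q\sup_QV_S\le E(0)+C|S|$.
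\end{proof}

This value of $\kappa$ is now fixed, and $V=0$ from here on.

\begin{corollary}\label{cor:field}
In every approximate ground state of $H_{Z_\by}(\by)$ we have $\la|\nabla\phi(x)|^2\ra\le C$ for all $x\in\R^3$.
\end{corollary}

\begin{proof}
Let $S$ be the union of the unit cubes that meet $B_1(x)$. Proposition \ref{prop:cond} gives $\la\D(\mu)-\D_S(\mu)\ra\le C$. By \eqref{eq:var}, $\D_S(\mu)\le\D(\mu+\sigma)+\kappa^{-1}\|\sigma\|^2$ for every $\sigma\in L^2(S)$ of mean zero. Taking $\sigma=t\,\partial_l\chi_x$ and optimizing over $t$ and $l$ yields
\[
 \D(\mu)-\D_S(\mu)\ge c|\nabla(\chi*\phi)(x)|^2 .
\]
It remains to note that $\phi-\chi*\phi=U*\mu$ and $|\nabla(U*\mu)(x)|\le C(1+N_{B_2(x)})$.
\end{proof}

\subsection{Neumann subproblems and the area law}
Let $\Psi$ be an approximate ground state of $H_{Z_\by}(\by)$, for instance a ground state. In accordance with \eqref{eq:split}, the energy that it stores in a Borel set $A$ is
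\[
 \E_\Psi(A)=\sum_j\|1_A(x_j)\nabla_j\Psi\|^2+\frac12\Bigl\la\sum_{\xi_\alpha\in A}\Bigl(\sum_{\beta\ne\alpha}q_\alpha q_\beta v(\xi_\alpha-\xi_\beta)-\D(\chi)q_\alpha^2\Bigr)+\int_A|\nabla\phi|^2\Bigr\ra .
\]
This is a finite signed measure. By Lemma \ref{lem:local} and Corollary \ref{cor:field},
\begin{equation}\label{eq:density}
 |\E_\Psi(\R^3)-\E(\by)|\le1,\qquad |\E_\Psi|(Q)\le C\quad\text{for every unit cube }Q.
\end{equation}
We can now prove the main result.

\begin{theorem}[Area law]\label{th:area}
There is a constant $C=C(Z_{\max},\varsigma)$ such that, for every configuration $\by$ and every nonempty bounded set $A\subset\R^3$,
\begin{equation}\label{eq:area}
 \bigl|\E(\by)-\E(\by\cap A)-\E(\by\setminus A)\bigr|\le CP(A).
\end{equation}
If $A$ is a Borel set, then every approximate ground state $\Psi$ of $H_{Z_\by}(\by)$ satisfies
\begin{equation}\label{eq:locallaw}
 \bigl|\E_\Psi(A)-\E(\by\cap A)\bigr|\le CP(A).
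\end{equation}
\end{theorem}

\begin{proof}
Let $d$ be the distance to $\partial A$, taken with a negative sign in $A$. It is $1$-Lipschitz. Define $O_\pm=\{\pm d>0\}$ and $\Omega_\pm=\{\pm d\ge2\}$. Let $S$ be the union of the unit cubes that meet $\{|d|\le5\}$, so that $|S|\le CP(A)$. On each side of $\partial A$ we pose a Neumann problem for the field:
\[
 \D_\pm(f)=\sup_{\varphi\in\HH}\Bigl\{2\int f\varphi-\int_{O_\pm}|\nabla\varphi|^2-\kappa\int_{S\cap O_\pm}\varphi^2\Bigr\}\in[0,\infty].
\]
Let $\E_\pm(\by)$ be the infimum of $\la H_N^\sr+\frac12\D_\pm(\mu)\ra$, formed with the nuclei $\by\cap\Omega_\pm$, over all $N\ge0$ and all states that vanish outside $\Omega_\pm^N$. Steps 1 and 2 will show that these infima are finite.

\emph{1. Restriction.} We claim that
\begin{equation}\label{eq:restrict}
 \E_\pm(\by)\le\E_\Psi(O_\pm)+C|S| .
\end{equation}
We treat the sign $+$; the other case is identical. Let $N=Z_\by$, and let $\eta$ and $\eta'$ be the sine and cosine of $\frac\pi2\min\{1,(d-2)_+\}$. For $I\subset\{1,\dots,N\}$ set
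\[
 \Psi_I=\prod_{j\in I}\eta(x_j)\prod_{j\notin I}\eta'(x_j)\,\Psi,\qquad\text{so that}\quad\sum_I|\Psi_I|^2=|\Psi|^2 .
\]
Let $H_I^\sr$ and $\mu_I$ be formed with the electrons in $I$ and the nuclei in $\Omega_+$. When the other electrons are frozen, $\Psi_I$ is a multiple of an admissible state. Therefore
\[
 \E_+(\by)\le\sum_I\bigl\la\Psi_I,(H_I^\sr+\tfrac12\D_+(\mu_I))\Psi_I\bigr\ra .
\]

The kinetic terms add up to $\sum_j\|\nabla_j(\eta(x_j)\Psi)\|^2$. Where $\Psi_I\ne0$, all particles with $d\ge3$ are retained and all particles with $d<2$ are omitted. Since $v$ has range $2$, the contribution of $H_I^\sr$ differs from the corresponding part of $\E_\Psi(O_+)$ only through particles in $S$. By Lemma \ref{lem:local} the difference is $\OO(|S|)$.

For the field let $\theta=\min\{1,d_+\}$, which equals $1$ on $\operatorname{supp}\mu_I$. Testing $-\Delta\phi=\mu$ with $\theta\varphi\in\HH$ gives
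\[
 \int\mu_I\varphi=\int\theta\,\nabla\phi\cdot\nabla\varphi-\int\sigma_I\varphi,\qquad \sigma_I=\theta(\mu-\mu_I)-\nabla\theta\cdot\nabla\phi .
\]
The function $\sigma_I$ vanishes almost everywhere outside $\{0<d\le4\}\subset S\cap O_+$. Hence
\[
 \D_+(\mu_I)\le\int_{O_+}|\nabla\phi|^2+\frac1\kappa\|\sigma_I\|^2\le\int_{O_+}|\nabla\phi|^2+C\int_S\bigl((\chi*|q|)^2+|\nabla\phi|^2\bigr).
\]
The last integral has expectation $\OO(|S|)$, by Lemma \ref{lem:local} and Corollary \ref{cor:field}. This proves \eqref{eq:restrict}.

\emph{2. Gluing.} Take admissible states for $\E_+(\by)$ and $\E_-(\by)$, with smeared charges $\mu_+$ and $\mu_-$, and form their antisymmetrized product. Since $\operatorname{dist}(\Omega_+,\Omega_-)\ge4$, there are no exchange terms and no short-range interactions between the two sides. By definition, $\D_S(\mu_++\mu_-)\le\D_+(\mu_+)+\D_-(\mu_-)$. We apply Proposition \ref{prop:cond} to $\by'=\by\cap(\Omega_+\cup\Omega_-)$, and restore the other nuclei by Corollary \ref{cor:nuc}:
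\begin{equation}\label{eq:glue}
 \E(\by)\le\E(\by')+C|S|\le\E_+(\by)+\E_-(\by)+C|S| .
\end{equation}

\emph{3. Conclusion.} By \eqref{eq:density}, $\E_\Psi(O_+)+\E_\Psi(O_-)=\E(\by)+\OO(|S|)$. Together with \eqref{eq:restrict} and \eqref{eq:glue}, this implies for every configuration that
\[
 \E_\pm(\by)=\E_\Psi(O_\pm)+\OO(|S|),\qquad \E(\by)=\E_+(\by)+\E_-(\by)+\OO(|S|).
\]
In particular $\E_\pm(\emptyset)=\OO(|S|)$. Since $\E_\pm(\by)$ depends only on $\by\cap\Omega_\pm$, the second relation applied to $\by\cap A$ and to $\by\setminus A$ gives
\[
 \E(\by\cap A)=\E_-(\by)+\OO(|S|),\qquad\E(\by\setminus A)=\E_+(\by)+\OO(|S|).
\]
This proves \eqref{eq:area}. It also proves \eqref{eq:locallaw}, because $O_-\subset A\subset O_-\cup S$.
\end{proof}

\begin{remark}
1. Taking $A$ to be a single point and iterating, we see that
\begin{equation}\label{eq:lip}
 |\E(\by)-\E(\by')|\le C\,\#(\by\setminus\by')\quad\text{for }\by'\subset\by,\qquad |\E(\by)|\le C\,\#\by .
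\end{equation}
Thus the energy of a vacancy, interstitial or impurity is bounded uniformly over all hosts.

2. The order $P(A)$ in \eqref{eq:area} cannot be improved. Place protons at $(n,\pm\varsigma/2)$ for $n\in\{1,\dots,L\}^2$, and let $A=[0,L+1]^3$. Each of the two layers has minimal distance $1$, so its energy is at most $C_0L^2$. By \eqref{eq:split}, $\E(\by)\ge(\frac1{4\pi\varsigma}-C_0)L^2$. In both bounds $C_0$ is independent of $\varsigma$. For small fixed $\varsigma$ the left-hand side of \eqref{eq:area} therefore exceeds $L^2$ for all $L$.
\end{remark}

\section{The Cauchy--Born Approximation}\label{sec:cb}

\subsection{Dependence on the nuclear positions}
For $u:\R^3\to\R^3$ let $\by+tu$ be the configuration with positions $y_k+tu(y_k)$. In the next lemma its minimal distance is at least $\varsigma/2$, so all earlier results apply to it.

\begin{lemma}\label{lem:deform}
Let $u$ be $1$-Lipschitz and vanish outside a ball of radius $R\ge1$. On $|t|\le\frac12$, the function $\E(\by+tu)$ is $CR^3$-Lipschitz, and $\E(\by+tu)-CR^3t^2$ is concave.
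\end{lemma}

\begin{proof}
We show that there are $t_0=t_0(\varsigma)>0$ and $\ell\in\R$ with $|\ell|\le CR^3$ such that
\begin{equation}\label{eq:touch}
 \E(\by+tu)\le\E(\by)+t\ell+CR^3t^2\qquad\text{for }|t|\le t_0 .
\end{equation}
Both claims follow by applying \eqref{eq:touch} at each $\by+su$, $|s|\le\frac12$, to the field $\frac12u\circ(\mathrm{id}+su)^{-1}$. This field satisfies the same assumptions as $u$.

Only the values $u(y_k)$ matter. We replace $u$ by $\chi*u$ and restore these values by adding bump functions of radius $\varsigma/2$. We may thus assume that $u$ is smooth, that $|\nabla u|+|\nabla^2u|\le C$, and that $u$ vanishes outside a ball $B$ of radius $R+2$. Choose $t_0$ with $t_0|\nabla u|\le\frac12$. Let $X_t=\mathrm{id}+tu$ and $J_t=\det\nabla X_t$. We transport an approximate ground state $\Psi$ by
\[
 \Psi_t(X_t(x_1),\dots,X_t(x_N))=\prod_jJ_t(x_j)^{-1/2}\,\Psi(\bx),
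\]
and evaluate the energy of $\Psi_t$ in the original variables.

The kinetic energy is $\sum_j\|\nabla X_t(x_j)^{-\rm T}(\nabla_j\Psi-\frac12\Psi\nabla\log J_t(x_j))\|^2$, and the $j$-th integrand depends on $t$ only where $x_j\in B$. The first two $t$-derivatives of $v(X_t(\xi_\alpha)-X_t(\xi_\beta))$ are bounded by $C|\xi_\alpha-\xi_\beta|^{-1}$. They vanish unless one of the two points is in $B$ and their distance is at most $4$. By Lemma \ref{lem:local}, the first two derivatives of the short-range energy are $\OO(R^3)$.

For the field energy $\D_t$ we change variables in \eqref{eq:var}. With
\[
 \mu_t(x)=\sum_\alpha q_\alpha\,\chi\bigl(X_t(x)-X_t(\xi_\alpha)\bigr)J_t(x),\qquad M_t=J_t\,\nabla X_t^{-1}\nabla X_t^{-\rm T},
\]
and with the trial field written as $\phi+\psi$, we obtain
\begin{align*}
 \D_t={}&2\int\mu_t\phi-\int M_t\nabla\phi\cdot\nabla\phi\\
 &+\max_{\psi\in\HH}\Bigl\{2\int(\mu_t-\mu)\psi-2\int(M_t-M_0)\nabla\phi\cdot\nabla\psi-\int M_t\nabla\psi\cdot\nabla\psi\Bigr\}.
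\end{align*}
Let $B'$ be the ball of radius $R+6$ concentric with $B$, and let
\[
 \Theta=\int_{B'}\bigl(|\nabla\phi|^2+(1_{B_2(0)}*|q|)^2\bigr).
\]
Then $\la\Theta\ra\le CR^3$, by Lemma \ref{lem:local} and Corollary \ref{cor:field}. For $l=1,2$, the $l$-th $t$-derivative of each summand of $\mu_t$ is bounded, has mean zero, and vanishes outside $B_2(\xi_\alpha)$. It vanishes identically unless this ball meets $B$. Poincar\'e's inequality in $L^1$ on each of these balls gives
\[
 \Bigl|\int\partial_t^l\mu_t\,\psi\Bigr|\le C\Theta^{1/2}\|\nabla\psi\|_{L^2(B')} .
\]
Moreover $M_t\ge c$ and $|\partial_t^lM_t|\le C1_B$. Hence the first line of $\D_t$ has first and second derivatives $\OO(\Theta)$, and the maximum lies between $0$ and $Ct^2\Theta$.

The energy of $\Psi_t$ is thus at most $\la H_{Z_\by}(\by)\ra+t\ell_\Psi+CR^3t^2$, with $|\ell_\Psi|\le CR^3$. We obtain \eqref{eq:touch} from a sequence of approximate ground states along which the energy tends to $\E(\by)$ and $\ell_\Psi$ converges.
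\end{proof}

\subsection{The stored energy function}
Let $\LL\subset\R^3$ be a locally finite $\Z^3$-periodic set of sites, carrying periodic charges in $\{1,\dots,Z_{\max}\}$. Fix $K\ge1$, and let $\mathbb M_K$ be the set of matrices with operator norms $|F|,|F^{-1}|\le K$. A \emph{deformation} is a $K$-bi-Lipschitz homeomorphism $y$ of $\R^3$. From now on constants may also depend on $\LL$ and $K$.

\begin{proposition}\label{prop:W}
For every invertible $F$ the limit $W(F)=\lim_{L\to\infty}L^{-3}\E\bigl(F(\LL\cap[0,L)^3)\bigr)$ exists. For $F\in\mathbb M_K$ and every nonempty bounded Borel set $A$,
\begin{equation}\label{eq:W}
 \bigl|\E(F(\LL\cap A))-W(F)|A|\bigr|\le CP(A).
\end{equation}
\end{proposition}

\begin{proof}
Let $\by_L=F(\LL\cap[0,L)^3)$ for $L\in\mathbb N$. By \eqref{eq:lip} the sequence $L^{-3}\E(\by_L)$ is bounded. Let $W(F)$ be one of its limit points. It suffices to prove \eqref{eq:W}, since for cubes this shows that $W(F)$ is the limit.

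Replacing $A$ by the union of the unit cubes that it meets changes the volume and the number of sites by $\OO(P(A))$, and increases $P$ by at most a constant factor. By \eqref{eq:lip} we may therefore assume that $A$ is a union of unit cubes.

Let $\Psi$ be an approximate ground state for $\by_L$. We sum $\E_\Psi(F(A+n))$ over the $L^3+o(L^3)$ vectors $n\in\Z^3$ with $A+n\subset[0,L)^3$. By \eqref{eq:locallaw}, each term equals $\E(F(\LL\cap A))+\OO(P(A))$. On the other hand, these translates cover each point of $[0,L)^3$ exactly $|A|$ times, except in a boundary layer of fixed width. By \eqref{eq:density} and \eqref{eq:locallaw} the sum equals
\[
 |A|\,\E_\Psi\bigl(F[0,L)^3\bigr)+o(L^3)=|A|\,\E(\by_L)+o(L^3).
\]
We divide by $L^3$ and pass to the limit along the chosen subsequence.
\end{proof}

The function $W$ is frame indifferent, because $\E$ is invariant under rigid motions.

\subsection{Consistency}
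A \emph{cell} is a bounded convex Borel set $T$ with nonempty interior. We set $h_T=1+\operatorname{diam}T$, so that $P(T)\le Ch_T^2$.

\begin{lemma}\label{lem:cell}
For every cell $T$, deformation $y$ and $F\in\mathbb M_K$,
\[
 \bigl|\E(y(\LL\cap T))-W(F)|T|\bigr|\le C\bigl(h_T^2+h_T^3\|\nabla y-F\|_{L^\infty(T)}\bigr).
\]
Moreover, $W$ is Lipschitz continuous on $\mathbb M_K$.
\end{lemma}

\begin{proof}
Let $\delta=\|\nabla y-F\|_{L^\infty(T)}$. If $K\delta>\frac12$, the estimate follows from \eqref{eq:lip}. Otherwise fix $x_0\in T$ and define $u(Fx)=y(x)-y(x_0)-F(x-x_0)$ for $x\in T$, and $u=0$ outside $B_{2Kh_T}(Fx_0)$. This map is $K\delta$-Lipschitz, and by Kirszbraun's theorem it extends to $\R^3$ with the same constant. Up to a translation, $y(\LL\cap T)=F(\LL\cap T)+u$. By Lemma \ref{lem:deform}, its energy differs from $\E(F(\LL\cap T))$ by at most $C\delta h_T^3$. Now apply \eqref{eq:W}. The last claim follows by taking $y$ linear and $T$ a large cube.
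\end{proof}

\section{Atomistic-to-Continuum Coupling}\label{sec:ac}

Let the continuum region $\Omega^\cb$ be the disjoint union of a finite family $\mathcal T$ of cells. A \emph{coupled configuration} is a configuration $\by$ together with a deformation $y$ such that
\[
 \by\cap y(\Omega^\cb)=y(\LL\cap\Omega^\cb).
\]
The remaining nuclei $\by_{\rm at}=\by\setminus y(\Omega^\cb)$ form the atomistic region. They need not be related to $\LL$. We treat them as an isolated neutral molecule and define
\[
 \E^\ac(\by)=\E(\by_{\rm at})+\int_{\Omega^\cb}W(\nabla y)\dd x .
\]

\subsection{Consistency of the energy}
Let $\operatorname{osc}_T\nabla y$ denote the essential oscillation of $\nabla y$ on $T$.

\begin{theorem}\label{th:ac}
For every coupled configuration,
\begin{equation}\label{eq:ac}
 \bigl|\E(\by)-\E^\ac(\by)\bigr|\le C\sum_{T\in\mathcal T}\bigl(h_T^2+h_T^3\operatorname{osc}_T\nabla y\bigr),
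\end{equation}
where $C=C(Z_{\max},\varsigma,\LL,K)$ does not depend on $\by_{\rm at}$.
\end{theorem}

\begin{proof}
We remove the sets $y(T)$ one after another. Since $P(y(T))\le Ch_T^2$, Theorem \ref{th:area} gives
\[
 \Bigl|\E(\by)-\E(\by_{\rm at})-\sum_T\E(y(\LL\cap T))\Bigr|\le C\sum_Th_T^2 .
\]
On each cell we apply Lemma \ref{lem:cell} with $F=\nabla y(x)$ and average over $x\in T$.
\end{proof}

If $y$ is piecewise affine on a shape-regular mesh with cells of size $h\ge1$, the right-hand side of \eqref{eq:ac} is $\OO(|\Omega^\cb|/h)$. The error is then of first order in the ratio of the lattice spacing to the mesh size. For smooth deformations we obtain the Cauchy--Born rule.

\begin{corollary}\label{cor:cb}
Let $\Omega$ be a bounded Lipschitz domain, $Y$ a deformation with Lipschitz gradient, and $y_\varepsilon(x)=\varepsilon^{-1}Y(\varepsilon x)$. There is a constant $C$, depending also on $\Omega$ and $Y$, such that for $0<\varepsilon\le1$,
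\[
 \Bigl|\varepsilon^3\,\E\bigl(y_\varepsilon(\LL\cap\varepsilon^{-1}\Omega)\bigr)-\int_\Omega W(\nabla Y)\dd x\Bigr|\le C\varepsilon^{1/2}.
\]
\end{corollary}

\begin{proof}
Let $\mathcal T$ consist of the cubes of a grid of spacing $\varepsilon^{-1/2}$ that lie in $\varepsilon^{-1}\Omega$. Then $\operatorname{osc}_T\nabla y_\varepsilon\le C\varepsilon^{1/2}$, and the right-hand side of \eqref{eq:ac} is $\OO(\varepsilon^{-5/2})$. The remaining volume and the number of remaining nuclei are also $\OO(\varepsilon^{-5/2})$, and \eqref{eq:lip} bounds their energy.
\end{proof}

\subsection{Consistency of the forces}
The area law does not depend on the total number of nuclei. It therefore gives information about the forces in a single window, whatever lies outside.

Let $\Omega_R\subset\Omega^\cb$ be an open cube of side $R\ge1$. Let $u\in C^{1,1}(\R^3;\R^3)$ vanish outside $\Omega_R$, and assume that
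\begin{equation}\label{eq:window}
 |\nabla u|\le1,\qquad |\nabla^2u|+|\nabla^2y|\le K/R\quad\text{in }\Omega_R .
\end{equation}
Let $\by_t$ be obtained from $\by$ by replacing $y$ with $y+tu$. We denote by $D\E(\by)\cdot u$ the right derivative of $\E(\by_t)$ at $t=0$. Wherever $\E$ is differentiable, this is minus the virtual work of the forces on the nuclei. Set $I(t)=\int_{\Omega_R}W(\nabla y+t\nabla u)\dd x$.

\begin{theorem}\label{th:force}
Under \eqref{eq:window} the derivative $D\E(\by)\cdot u$ exists. For $0<t\le1/(2K)$,
\begin{equation}\label{eq:force}
 \frac{I(t)-I(0)}t-\varrho\le D\E(\by)\cdot u\le\frac{I(0)-I(-t)}t+\varrho,\qquad \varrho=CR^3\Bigl(t+\frac{R^{-1/2}}{t}\Bigr).
\end{equation}
If $W$ is of class $C^{1,1}$ in the $r_0$-neighbourhood of $\nabla y(\Omega_R)$, then
\begin{equation}\label{eq:stress}
 \frac1{R^3}\Bigl|D\E(\by)\cdot u-\int_{\Omega_R}DW(\nabla y):\nabla u\dd x\Bigr|\le C'R^{-1/4},
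\end{equation}
where $C'$ depends also on $r_0$ and the Lipschitz constant of $DW$. Neither constant depends on the nuclei outside $y(\Omega_R)$.
\end{theorem}

\begin{proof}
We apply Lemma \ref{lem:deform} to the field $K^{-1}u\circ y^{-1}$. It shows that $\E(\by_t)-CR^3t^2$ is concave for $|t|\le1/(2K)$. Hence the right derivative exists and
\[
 \frac{\E(\by_t)-\E(\by)}t-CR^3t\le D\E(\by)\cdot u\le\frac{\E(\by)-\E(\by_{-t})}t+CR^3t .
\]
In this range $y+tu$ is $2K$-bi-Lipschitz and maps $\Omega_R$ onto $y(\Omega_R)$. We divide $\Omega_R$ into $\lceil R^{1/2}\rceil^3$ equal cubes and apply Theorem \ref{th:ac} with $\Omega_R$ as the continuum region:
\[
 \E(\by_t)=\E\bigl(\by\setminus y(\Omega_R)\bigr)+I(t)+\OO(R^{5/2}).
\]
The first term on the right does not depend on $t$, which proves \eqref{eq:force}. For \eqref{eq:stress} we choose $t=\frac12\min\{r_0,1/K\}R^{-1/4}$ and expand $I$.
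\end{proof}

\begin{remark}
Convergence holds generically without any assumption on $W$. Let $y=RY(\cdot/R)$ and $u=Ru_1(\cdot/R)$ for fixed $Y$ and $u_1$ on a fixed cube of side one. Let $R\to\infty$ and then $t\to0$ in \eqref{eq:force}. This gives
\[
 R^{-3}D\E(\by)\cdot u\to\int DW(\nabla Y):\nabla u_1\dd x,
\]
provided that $W$ is differentiable at $\nabla Y(x)$ for almost every $x$. By Lemma \ref{lem:cell} and the theorems of Rademacher and Fubini, this condition holds after adding almost any small linear map to $Y$.
\end{remark}

\subsection{Error estimates}
Let $\mathcal Y$ be a set of coupled configurations with the same $K$ and $\mathcal T$, on which the right-hand side of \eqref{eq:ac} is at most $\eta$. For example, $y$ may range over a finite element space while the atomistic nuclei move subject only to the constraints above. Let $\mathcal F:\mathcal Y\to\R$ be the potential of the external loads.

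\begin{corollary}\label{cor:min}
Suppose that $\bar\by$ minimizes $\E+\mathcal F$ and that $\bar\by_\ac$ minimizes $\E^\ac+\mathcal F$ over $\mathcal Y$. Then each minimizes the other functional up to $2\eta$. If, for some $\gamma>0$, the stability condition
\[
 (\E^\ac+\mathcal F)(\by)-(\E^\ac+\mathcal F)(\bar\by_\ac)\ge\gamma\,\|\nabla y-\nabla\bar y_\ac\|_{L^2(\Omega^\cb)}^2
\]
holds on $\mathcal Y$, then $\|\nabla\bar y-\nabla\bar y_\ac\|_{L^2(\Omega^\cb)}^2\le2\eta/\gamma$.
\end{corollary}

\begin{proof}
The two functionals differ by at most $\eta$, which gives the first claim. For the second we insert $\by=\bar\by$ into the stability condition.
\end{proof}

\section{Conclusions and Outlook}

We have shown that the exact ground state energy of Coulomb matter with separated nuclei is additive up to the area of the interface, and that the energy stored in a region is determined to the same accuracy by the nuclei it contains. This is enough to derive the Cauchy--Born energy from the many-electron Schr\"odinger operator and to couple it to a quantum region of arbitrary structure.

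The results have clear limits. The interface error is of the order of its area, so the coupling does not resolve the formation energy of a single point defect. The forces are controlled only after testing with slowly varying displacements, and ghost forces at the interface are not removed. The regularity of $W$ in \eqref{eq:stress} and the stability condition in Corollary \ref{cor:min} are assumptions on the material, which may fail at a phase transition. The area law, Theorem \ref{th:ac}, Corollary \ref{cor:cb} and \eqref{eq:force} need no such assumptions. We do not claim that the exponents $1/2$ and $1/4$ are optimal.

Two questions seem natural. One is whether \eqref{eq:intro} holds for the free energy at positive electronic temperature. The other is whether, for a crystal, the interface term divided by the area converges to a surface energy.

\end{document}
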